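\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*),leftmargin=0.8cm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scC}{\mathcal{C}}
\newcommand{\scM}{\mathcal{M}}
\newcommand{\scN}{\mathcal{N}}
\newcommand{\scU}{\mathcal{U}}
\newcommand{\scW}{\mathcal{W}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\Arel}{A^{\mathrm{rel}}}
\renewcommand{\epsilon}{\varepsilon}

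\title{Transcendence of stability thresholds of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The stability threshold, or $\delta$-invariant, of a Fano variety determines whether the variety is K-stable. For an $n$-dimensional log Fano pair, Liu, Xu and Zhuang proved that it is rational whenever it is less than $(n+1)/n$.

We show that in general it need not even be algebraic. We construct a klt Fano variety, and a log Fano pair on a smooth threefold, whose stability thresholds are transcendental. In each case the threshold is computed by a unique divisor, whose associated ring is not finitely generated. The main tool is an exact formula for the stability threshold of a fibration over the projective line in adiabatic classes.
\end{abstract}

\maketitle

\section{Introduction}

Consider a complex log Fano pair $(X,\Delta)$ of dimension $n$. Its \emph{stability threshold} $\delta(X,\Delta)$, introduced by Fujita--Odaka \cite{FO}, is a limit of log canonical thresholds, and the pair is K-stable exactly when $\delta(X,\Delta)>1$ \cite{FO,BJ,LXZ}. Each term of the limit is rational, and this paper concerns the basic question of whether the limit is too. The answer is known to be positive in several cases:
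\begin{enumerate}
\item $\delta(X,\Delta)<\frac{n+1}{n}$. This is a consequence of the finite generation theorem of Liu--Xu--Zhuang \cite{LXZ}, and covers all pairs which are not K-stable.
\item $X$ is toric and $\Delta=0$. Blum--Jonsson give a formula for the threshold in terms of the barycentre of the moment polytope \cite{BJ}.
\item $X$ is a smooth del Pezzo surface and $\Delta=0$. Here the thresholds have been computed \cite{AZ,book}.
\end{enumerate}

The proof in the first case uses the upper bound to realise a minimising valuation as a log canonical place of a complement. It says nothing about larger thresholds. We show that rationality fails in general, and that algebraicity fails with it.

\begin{theorem}\label{intro-fano}
There is a klt Fano variety $W$ such that $\delta(W)$ is transcendental.
\end{theorem}

\noindent The variety $W$ has large dimension. If one allows a boundary, there are examples on a smooth threefold.

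\begin{theorem}\label{intro-threefold}
Let $X$ be the blow-up of $\pr^2\times\pr^1$ at three non-collinear points of $\pr^2\times\{\infty\}$. There is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is log Fano and $\delta(X,\Delta)$ is transcendental.
\end{theorem}

\noindent More precisely, in both results $1/\delta=r_1-r_2\vartheta$, where $r_1,r_2$ are positive rational numbers and
\begin{equation}\label{theta}
\vartheta=\frac{5\pi^2}{54}+\frac{\pi}{5\sqrt3}.
\end{equation}
The number $\vartheta$ is transcendental by Lindemann's theorem. The examples are K-stable, as they must be by (i). Our method does not decide what happens for smooth Fano varieties with no boundary, or for log del Pezzo surfaces.

Irrational numbers are familiar among other asymptotic invariants. Volumes of line bundles can be irrational, by Cutkosky \cite{Cutkosky}, and transcendental, by K\"uronya--Lozovanu--Maclean \cite{KLM}. The local variant of $\delta$ takes a quadratic irrational value at certain points of a cubic surface \cite{AZ}. We know of no earlier transcendental stability threshold. There are two obstacles to finding one on a Fano variety. Section rings of divisors on a log Fano pair are finitely generated \cite{BCHM}, so the transcendence has to come from a higher birational model. Moreover, $\delta$ is an infimum over \emph{all} valuations, so it is not enough to exhibit one valuation with transcendental invariants.

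We deal with the second obstacle by working in adiabatic classes. Let $f:X\to\pr^1$ be a morphism with connected fibres $F_t$ from a smooth projective variety of dimension at least two, and write $F$ for the class of a fibre. Hattori described the leading order behaviour of the stability threshold of $H+kF$, as $k\to\infty$, through the log canonical thresholds of the fibres \cite{Hattori}. Transcendence cannot be read off from an asymptotic statement, and we prove an exact one.

\begin{theorem}\label{intro-adiabatic}
Let $(X,\Theta)$ be klt and let $c>0$. Suppose that $(X,\Theta+cF_0)$ is log canonical with a unique log canonical place $E$, and that $(X,\Theta+cF_t)$ is klt for every $t\neq0$. Then for each ample $H$ and all $k\gg0$, the stability threshold $\delta(X,\Theta;H+kF)$ is computed by $E$, and by no other divisor.
\end{theorem}

On the threefold of Theorem \ref{intro-threefold}, the boundary has two roles. It selects the divisor $E$, and it absorbs the difference between $-K_X$ and a small multiple of the adiabatic class. The three points blown up over $\infty$, together with six infinitely near points determined by $E$ over $0$, give a blow-up of $\pr^2$ at nine points. This surface has infinitely many $(-1)$-curves, and summing over its Zariski chambers produces $\vartheta$. To remove the boundary, we replace it by the degenerate fibres of a Fano fibration $W\to X$.

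It follows that the finite generation theorem of \cite{LXZ} also fails without a bound on the threshold.

\begin{corollary}\label{intro-fg}
In each of the examples above, there is a unique prime divisor $E$ over the variety which computes the stability threshold. If $L$ denotes the anti-log-canonical class and $rL$ is Cartier, the algebra
$$\bigoplus_{m,j\geq0}\{s\in H^0(mrL):\ord_E(s)\geq j\}$$
is not finitely generated.
\end{corollary}

\vspace{4mm}\noindent{\bf Outline:} Section \ref{sec:prelims} recalls the definitions. Section \ref{sec:adiabatic} proves Theorem \ref{intro-adiabatic}, in a form that allows small changes of the boundary and the class. Section \ref{sec:surface} contains the calculation on the nine-point blow-up. Theorems \ref{intro-fano} and \ref{intro-threefold} and Corollary \ref{intro-fg} are proved in Section \ref{sec:results}.

\section{Preliminaries}\label{sec:prelims}

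\subsection{Singularities of pairs}

We work over $\C$ and follow the terminology of \cite{KM}. A \emph{valuation} always means a positive rational multiple of $\ord_E$, for a prime divisor $E$ over the variety. Log discrepancies are written $A_{X,\Delta}(v)$. A pair $(X,\Delta)$ is \emph{log Fano} if $X$ is projective, $\Delta$ is an effective $\Q$-divisor, the pair is klt and $-K_X-\Delta$ is ample. When $\Delta=0$ we call $X$ a \emph{klt Fano variety}.

We use two standard facts repeatedly. An effective $\Q$-divisor on a smooth variety with multiplicity at most one at every point defines a log canonical (lc) pair. Secondly, let $G$ be a normal Cartier prime divisor on a klt variety $X$, and let $D$ be an effective $\Q$-Cartier divisor not containing $G$. If $(G,D|_G)$ is lc, then $(X,G+D)$ is lc near $G$; this is inversion of adjunction \cite{Kawakita}.

\subsection{Stability thresholds}

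Let $(X,\Delta)$ be a projective klt pair and $L$ an ample $\Q$-divisor. Throughout, $m$ is a sufficiently divisible positive integer. A basis $s_1,\dots,s_{N_m}$ of $H^0(X,mL)$ defines a \emph{basis type divisor}
$$D=\frac1{mN_m}\sum_i\{s_i=0\}\sim_\Q L.$$
A valuation $v$ filters $H^0(X,mL)$ by order of vanishing, and the basis is \emph{compatible} with $v$ if each step of the filtration is spanned by some of the $s_i$. The maximum of $v(D)$ over all bases is attained by any compatible basis, and is denoted $S_m(L;v)$. Any two filtrations of a finite dimensional vector space admit a common compatible basis. Our use of this fact together with inversion of adjunction follows Abban--Zhuang \cite{AZ}.

\begin{theorem}\cite{BJ}
As $m\to\infty$, the numbers $S_m(L;v)$ converge to
$$S(L;v)=\frac1{\vol(L)}\int_0^\infty\vol(L;v\geq x)\,dx,$$
and the stability threshold is given by
$$\delta(X,\Delta;L)=\inf_v\frac{A_{X,\Delta}(v)}{S(L;v)}.$$
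\end{theorem}

\noindent Here $\vol(L;v\geq x)$ is the volume of the graded linear series of sections $s\in H^0(X,mL)$ with $v(s)\geq mx$. A valuation attaining the infimum is said to \emph{compute} the threshold. For a log Fano pair, $\delta(X,\Delta)=\delta(X,\Delta;-K_X-\Delta)$.

\section{Stability thresholds on fibrations}\label{sec:adiabatic}

In this section $X$ is a smooth projective variety of dimension $n\geq2$, the morphism $f:X\to\pr^1$ is surjective with connected fibres, and $(X,\Theta)$ is klt.

\begin{definition}
Let $v_0$ be a valuation with $v_0(F_0)=1$, and put $c=A_{X,\Theta}(v_0)$. We call $v_0$ \emph{critical} for $\Theta$ if
$$A_{X,\Theta}(v)>c\,v(F_t)$$
for every $t\in\pr^1$ and every valuation $v$ which is not proportional to $v_0$.
\end{definition}

\noindent This is the hypothesis of Theorem \ref{intro-adiabatic}, with $v_0=\ord_E/\ord_E(F_0)$. We assume it for the rest of the section.

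\subsection{Divisors close to the fibre class}

Choose a log resolution $\psi:X'\to X$ on which $E$ is a divisor, and write $F'_t=\psi^*F_t$. By generic smoothness, after further blow-ups in finitely many fibres there are a finite set $\Sigma\subset\pr^1$ containing $0$ and a simple normal crossings divisor $\sum G_i$ such that:
\begin{enumerate}
\item $\sum G_i$ contains the exceptional locus, the strict transform of $\Theta$ and the fibres over $\Sigma$, and its vertical components lie over $\Sigma$;
\item for $t\notin\Sigma$, the fibre $F'_t$ is smooth and $F'_t+\sum G_i$ has simple normal crossings.
\end{enumerate}
We call such a resolution \emph{adapted}. Write $K_{X'}+\sum a_iG_i=\psi^*(K_X+\Theta)$. Let $m_i$ be the multiplicity of $G_i$ in its fibre, with $m_i=0$ if $G_i$ is horizontal. As $v_0$ is critical, there is a rational $\gamma>0$ with
\begin{equation}\label{gap}
c\leq1-3\gamma,\qquad a_i+cm_i\leq1-3\gamma\quad\text{for }G_i\neq E.
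\end{equation}

For an effective $\Q$-divisor $D$ on $X$, write
\begin{equation}\label{decomposition}
\psi^*D=\sum_tb_tF'_t+R+\Gamma,
\end{equation}
where $b_t\geq0$, the divisor $\Gamma$ is horizontal, and $R$ is effective, vertical and contains no entire fibre in its support. Fix a norm on $N^1(X)_\R$.

\begin{lemma}\label{lem:decomposition}
There is a constant $C_0\geq1$ such that, whenever $D\equiv xF+\xi$ with $x\in\R$ and $\xi\in N^1(X)_\R$:
\begin{enumerate}
\item for each vertical prime divisor $G\subset X'$, the divisor $\Gamma|_G$ has multiplicity at most $C_0\|\xi\|$ at every point;
\item the coefficients of $R$ are at most $C_0\|\xi\|$;
\item $\sum_tb_t\leq x+C_0\|\xi\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a very ample divisor $M$ on $X'$. We have
$$\Gamma\cdot F'_t\cdot M^{n-2}=\psi^*\xi\cdot F'_t\cdot M^{n-2}=O(\|\xi\|).$$
Each component $G$ of $F'_t$ contributes non-negatively, so $\Gamma\cdot G\cdot M^{n-2}=O(\|\xi\|)$. The degree of $\Gamma|_G$ bounds its multiplicities, proving (i).

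It follows that $R\cdot G\cdot M^{n-2}=(\psi^*\xi-\Gamma)\cdot G\cdot M^{n-2}=O(\|\xi\|)$ for each vertical $G$. By Zariski's lemma on a general complete intersection surface, the form $G\cdot G'\cdot M^{n-2}$ on the components of $F'_t$ has kernel $\R F'_t$. The part of $R$ over $t$ has a zero coefficient, and it vanishes unless $t$ lies in the finite set $\Sigma$. This gives (ii). Intersecting \eqref{decomposition} with $M^{n-1}$ gives (iii).
\end{proof}

Put $\kappa(v)=\gamma A_{X',E}(v)$. As $E$ is smooth, $\kappa(v)>0$ unless $v$ is proportional to $v_0$, in which case it vanishes.

\begin{proposition}\label{prop:lc}
There are $\epsilon>0$ and an open neighbourhood $\scU\subset N^1(X)_\R$ of $2cF$ with the following property. Let $\Delta$ be a $\Q$-divisor with
\begin{equation}\label{near}
0\leq\Delta\leq\Theta,\qquad A_{X,\Delta}(v_0)<c+\epsilon,
\end{equation}
and let $D$ be an effective $\Q$-divisor with class in $\scU$ and $v_0(D)=A_{X,\Delta}(v_0)$. Then for every valuation $v$,
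$$A_{X,\Delta}(v)-v(D)\geq\kappa(v).$$
\end{proposition}

\begin{proof}
Let $\scU$ be the ball of radius $\epsilon$ about $2cF$. Since $c\leq v_0(D)<c+\epsilon$, Lemma \ref{lem:decomposition}(ii) gives $c-C_0\epsilon\leq b_0\leq c+\epsilon$. By part (iii) of the Lemma, $b_t\leq c+2C_0\epsilon$ for \emph{every} $t$.

Write $K_{X'}+D'=\psi^*(K_X+\Delta+D)$. The coefficient of $E$ in $D'$ is one. For small $\epsilon$, it follows from \eqref{gap} and $\Delta\leq\Theta$ that
$$D'\leq E+(1-2\gamma)\Xi+\Gamma,$$
where $\Xi$ is the sum of the $G_i\neq E$ and of finitely many fibres over $\pr^1\setminus\Sigma$. The divisor $E+\Xi$ has simple normal crossings, so $(X',E+\Xi)$ is lc.

Assume also $C_0\epsilon\leq\gamma$. By Lemma \ref{lem:decomposition}(i) and inversion of adjunction, $(X',G+\gamma^{-1}\Gamma)$ is lc near $G$ for each vertical prime divisor $G$. These divisors cover $X'$ and include $E$, so $(X',E+\gamma^{-1}\Gamma)$ is lc. The result follows on taking log discrepancies in the convex combination
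$$E+(1-2\gamma)\Xi+\Gamma=(1-2\gamma)(E+\Xi)+\gamma(E+\gamma^{-1}\Gamma)+\gamma E.$$
\end{proof}

\subsection{The exact formula}

\begin{corollary}\label{cor:exact}
Let $\Delta$ satisfy \eqref{near}, let $L$ be ample, and put $\lambda=A_{X,\Delta}(v_0)/S(L;v_0)$. If $\lambda L\in\scU$, then $\delta(X,\Delta;L)=\lambda$, and only multiples of $v_0$ compute it.
\end{corollary}

\begin{proof}
Given $v$, let $D_m$ be the divisor of a basis of $H^0(X,mL)$ compatible with both $v$ and $v_0$. Put $\lambda_m=A_{X,\Delta}(v_0)/S_m(L;v_0)$. For large $m$, Proposition \ref{prop:lc} applies to $\lambda_mD_m$. In the limit we obtain $A_{X,\Delta}(v)-\lambda S(L;v)\geq\kappa(v)$.
\end{proof}

\begin{lemma}\label{lem:half}
For $H$ ample, $S(H+kF;v_0)=k/2+O(1)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Put $L=H+kF$ and $C_1=C_0\|H\|$. By Lemma \ref{lem:decomposition}, each effective $D\equiv L$ satisfies $b_0\leq v_0(D)\leq b_0+C_1\leq k+2C_1$. Thus $\vol(L;v_0\geq x)$ vanishes for $x>k+2C_1$, while for $x\geq C_1$
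$$\vol(L-xF)\leq\vol(L;v_0\geq x)\leq\vol(L-(x-C_1)F).$$
For $x\leq k$ we have $\vol(L-xF)=H^n+n(k-x)H^{n-1}\cdot F$. Integrating proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-adiabatic}]
By Lemma \ref{lem:half}, the class $c\,(H+kF)/S(H+kF;v_0)$ converges to $2cF$. Hence Corollary \ref{cor:exact} applies for $k\gg0$, with $\Delta=\Theta$.
\end{proof}

\section{Volumes on a nine-point blow-up}\label{sec:surface}

Let $C\subset\pr^2$ be a smooth cubic, with a flex as the origin of its group law. Choose points $o,o_1,o_2,o_3\in C$ which are linearly independent over $\Z$. In particular no three of them are collinear. Take local coordinates $(x,y)$ at $o$ with $C=\{y=0\}$, and let $u$ be the monomial valuation with $u(x)=1$ and $u(y)=6$. Then $A_{\pr^2}(u)=7$.

\subsection{A curve singling out the valuation}

\begin{lemma}\label{lem:curve}
There are an integer $N\geq2$ and a form $g$ of degree $3N$ such that $\nu=u(g)>7N$, the curve $\{g=0\}$ is smooth away from $o$, and $(\pr^2,\frac7\nu\{g=0\})$ is lc with $u$ as its only lc place.
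\end{lemma}

\begin{proof}
Let $Z\to\pr^2$ be the weighted blow-up extracting $u$. Let $E_u$ be the exceptional curve and $h$ the pullback of a line. Then $E_u^2=-1/6$ and $(Z,E_u)$ is plt. The osculating conic to $C$ at $o$ is smooth and has contact of order exactly five, as $o$ is not torsion. Its strict transform has class $2h-5E_u$ and square $-1/6$. So this curve and $E_u$ span the cone of curves of $Z$.

The class $3h-7E_u$ has degrees $1/6$ and $7/6$ on these curves, and is therefore ample. Hence $3Nh-\nu E_u$ is a very ample Cartier class for some integers $N\geq2$ and $\nu>7N$. Let $Q$ be a general member, and let $g$ define its image in $\pr^2$. The crepant pullback of $(\pr^2,\frac7\nu\{g=0\})$ is $(Z,E_u+\frac7\nu Q)$, which is plt by Bertini's theorem.
\end{proof}

\subsection{The volume function}

Let $Y$ be obtained by blowing up $o_1,o_2,o_3$, and then blowing up six times at $o$ along the strict transforms of $C$. Let $e_1,\dots,e_9$ be the total transforms of the exceptional curves, and put $e'=e_1+e_2+e_3$ and $e''=e_4+\dots+e_9$. We work in the space $\Lambda\subset N^1(Y)_\R$ of classes
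$$(d,a,b)=dh-ae'-be'',\qquad(d,a,b)^2=d^2-3a^2-6b^2.$$
The strict transform of the cubic, still denoted $C$, has class $-K_Y=(3,1,1)$ and is nef.

For integers $a,b\geq0$, sections of $(d,a,b)$ are the forms $s$ of degree $d$ with multiplicity at least $a$ at each $o_i$ and with $u(s)\geq6b$. Indeed, the $j$-th exceptional curve over $o$ has coefficient $j$ in $e''$. It defines the monomial valuation with weights $(1,j)$, which is at least $\frac j6u$.

The classes $\rho'=(1,1,0)$ and $\rho''=(2,0,1)$ have square $-2$, are orthogonal to $C$, and satisfy $\rho'+\rho''=C$. The reflections $D\mapsto D+(D\cdot\rho)\rho$ in these two classes generate an infinite dihedral group $\scW$ of isometries of the Picard lattice. It fixes $C$, and preserves $\Lambda$ and the positive cone. Put
$$\scC=\{(d,a,b):d\geq0,\ 3a\leq d,\ 3b\leq d\}=\R_{\geq0}C+\R_{\geq0}e'+\R_{\geq0}e''.$$
The next Lemma is a form of the classical Cremona reduction, which goes back to Nagata \cite{Nagata} in this setting. We write $a_+=\max(a,0)$.

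\begin{lemma}\label{lem:volume}
The cones $\sigma\scC$, for $\sigma\in\scW$, have disjoint interiors and contain all big classes in $\Lambda$. For $D=(d,a,b)\in\scC$,
$$\vol(\sigma D)=d^2-3a_+^2-6b_+^2.$$
\end{lemma}

\begin{proof}
We first show that $\scW$ preserves the nef classes in $\Lambda$. As $-K_Y$ is nef, a curve of negative square is a $(-1)$-curve or a $(-2)$-curve. A $(-2)$-curve $dh-\sum m_ie_i$ is disjoint from $C$, so
$$m_1o_1+m_2o_2+m_3o_3+(m_4+\dots+m_9)o=0$$
in the group law. By independence all four coefficients vanish, and then $d=0$. Thus $(-2)$-curves are orthogonal to $\Lambda$.

By Riemann--Roch, each integral class $e$ with $e^2=K_Y\cdot e=-1$ is effective. By the Hodge index theorem, a class in $\Lambda$ is therefore nef exactly when it lies in the closed positive cone and is non-negative on all such $e$. These conditions are $\scW$-invariant. We also see that $\sigma e'$ and $\sigma e''$ are effective.

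A big class has positive degree on $C$. The two reflections act on the function $(D\cdot\rho')/(D\cdot C)$ by $x\mapsto-x$ and $x\mapsto2-x$. So the half-space $D\cdot C>0$ is tiled by the translates of the region where $D\cdot\rho'=d-3a$ and $D\cdot\rho''=2d-6b$ are non-negative. If $D$ lies in this region and $\sigma D$ is big, then $d=\sigma D\cdot\sigma h>0$, as $\sigma h$ is nef. This proves the first statement.

For the second, by continuity we may take $D$ in the interior of $\scC$. The class $D_+=(d,a_+,b_+)$ has positive square, and is a non-negative combination of the nef classes $h$, $3h-e'$, $3h-e''$ and $C$. The difference $D-D_+$ is a non-negative combination of $e'$ and $e''$, and is orthogonal to $D_+$. Hence $\sigma D_+$ is nef and big, while $\sigma(D-D_+)$ is effective and orthogonal to it. By the Hodge index theorem this is the Zariski decomposition of $\sigma D$, so $\vol(\sigma D)=D_+^2$.
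\end{proof}

\subsection{Summing over the chambers}

Define
$$I_0=\int_0^\infty\vol(1,0,b)\,db,\qquad I(\mu)=\int_0^\mu\int_0^\infty\vol(1,a,b)\,db\,da.$$

\begin{proposition}\label{prop:integral}
The number $I_0$ is rational. On each compact interval in $(1/3,\infty)$, the function $I(\mu)+\vartheta/24$ is piecewise polynomial of degree at most four, with rational coefficients and finitely many break points, all rational.
\end{proposition}

\begin{proof}
For $n\in\Z$ put
$$h_n=(n^2+1,a_n,b_n),\qquad a_n=\frac{n(n+2)}3,\quad b_n=\frac{n(n-1)}3.$$
Then $h_0=h$, and the reflections in $\rho'$ and $\rho''$ send $h_n$ to $h_{1-n}$ and $h_{-2-n}$ respectively. So the elements of $\scW$ can be labelled $\sigma_n$, with $\sigma_n^{-1}h=h_n$, where $n$ runs over
$$\scN=\{n\in\Z:n\equiv0,1\bmod3\}.$$

The classes $\sigma_ne'$ and $\sigma_ne''$ have degrees $3a_n$ and $6b_n$ against $h$. For $n\notin\{-2,0,1\}$ these are positive, so $T_n=\sigma_n\scC\cap\{d=1\}$ is a triangle. As $|n|\to\infty$ the degrees tend to infinity, while the squares of the two classes and their products with $C$ are constant. The only class with $d=1$ and $D^2=D\cdot C=0$ is $(1,\frac13,\frac13)$, so the triangles $T_n$ shrink to this point.

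The volume is homogeneous of degree two, and $\sigma_n$ preserves Lebesgue measure in the coordinates $(d,a,b)$. Thus
$$J(n):=24\int_{T_n}\vol(1,a,b)\,da\,db=\int_{\sigma_n\scC}\vol(D)e^{-h\cdot D}=\int_{\scC}\vol(\sigma_nD)e^{-h_n\cdot D}.$$
Substitute $D=xC+ye'+ze''$, which has Jacobian $3$. By Lemma \ref{lem:volume},
\begin{align*}
J(n)&=3\int_{\R_{\geq0}^3}\left(9x^2-3(x-y)_+^2-6(x-z)_+^2\right)e^{-3x-3a_ny-6b_nz}\,dx\,dy\,dz\\
&=\frac1{9a_nb_n}-\frac1{27b_n(1+a_n)}-\frac4{27a_n(1+2b_n)}.
\end{align*}
In partial fractions this reads
\begin{align*}
J(n)={}&-\frac1{2n^2}-\frac{13}{36n}+\frac5{18(n-1)}-\frac7{180(n+2)}\\
&-\frac{n+1}{18(n^2+2n+3)}+\frac{8(2n-1)}{45(2n^2-2n+3)}.
\end{align*}

We sum over $\scN\setminus\{-2,0,1\}$, using symmetric partial sums and working modulo $\Q$. The last two terms are odd under $n\mapsto-2-n$ and $n\mapsto1-n$ respectively. Both involutions preserve $\scN$, so these terms have rational sum. For the others, the partial fraction expansions of $\cot$ and $\sin^{-2}$ give
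$$\sum\frac1{n^2}\equiv\frac{\pi^2}{27}+\frac{4\pi^2}{27},\qquad\sum\frac1n\equiv\frac\pi{3\sqrt3},\qquad\sum\frac1{n-1}\equiv\sum\frac1{n+2}\equiv-\frac\pi{3\sqrt3}.$$
Therefore
$$\sum J(n)\equiv-\frac{5\pi^2}{54}+\left(-\frac{13}{36}-\frac5{18}+\frac7{180}\right)\frac\pi{3\sqrt3}=-\vartheta\pmod\Q.$$

Now fix $\mu_0>1/3$. All but finitely many $T_n$ lie in the region $0<a<\mu_0$, $b>0$. For $\mu\geq\mu_0$, these contribute to $I(\mu)$ a constant in $\Q-\vartheta/24$, and they contribute nothing to $I_0$. Each of the finitely many remaining cones meets $\{d=1,\ a,b\geq0\}$ in a rational polygon, which is bounded since $D\cdot C\geq0$ on it. By Lemma \ref{lem:volume}, this polygon has a finite rational subdivision on whose pieces the volume is a quadratic polynomial with rational coefficients. Both claims follow.
\end{proof}

\section{Results on Fano varieties}\label{sec:results}

\subsection{The threefold}

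Let $X$ be the blow-up of $\pr^2\times\pr^1$ at the three points $(o_i,\infty)$, with its projection to $\pr^1$. Write $t$ for the coordinate on $\pr^1$, $H$ for the pullback of a line, and $P$ for the sum of the exceptional divisors. Let $T\sim3H-2P$ be the strict transform of the product of $\pr^1$ with the triangle through the $o_i$. The variety $X$ is toric, with boundary
$$\partial X=T+F_0+F_\infty\sim-K_X.$$
Checking degrees on the invariant curves shows that $dH-\mu P+kF$ is ample when $0<\mu<\min(d/2,k)$.

Take $N,g,\nu$ from Lemma \ref{lem:curve}. Define a valuation $v_0$, centred at $(o,0)$ and with $v_0(F_0)=1$, by
$$v_0\Big(\sum_is_it^i\Big)=\min_i\left(i+\frac{u(s_i)}\nu\right),\qquad s_i\in\C(\pr^2).$$
The corresponding divisor $E$ is extracted by a blow-up with weights $(1,6,\nu)$.

\begin{lemma}\label{lem:S}
Let $L=dH-\mu P+kF$ be a rational class with
\begin{equation}\label{range}
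d/3<\mu<\min(d/2,k).
\end{equation}
Then
$$L^3\,S(L;v_0)=3\left(\frac{k^2d^2}2-k\mu^3+\frac{\mu^4}4\right)+\frac{18}\nu\left((k-\mu)d^3I_0+d^4I(\mu/d)\right).$$
In particular, $L^3\,S(L;v_0)\in\Q-\frac{3d^4}{4\nu}\vartheta$.
\end{lemma}

\begin{proof}
Sections of $mL$ are the sums $\sum_{i=0}^{mk}s_it^i$, where $s_i$ is a form of degree $md$ with multiplicity at least $(i-m(k-\mu))_+$ at $o_1,o_2,o_3$. A basis compatible with $v_0$ is obtained by choosing a basis compatible with $u$ for each $i$. Put $a(x)=(x-k+\mu)_+$. Summing $v_0$ over such a basis and multiplying by $6/m^4$, we obtain in the limit
$$L^3\,S(L;v_0)=3\int_0^kx\left(d^2-3a(x)^2\right)dx+\frac{18}\nu\int_0^k\int_0^\infty\vol(d,a(x),b)\,db\,dx.$$
The Riemann sums converge, locally uniformly in $L$, because $h^0(Y,(d,a,b))$ is monotone in each variable and the volume is continuous. Evaluating gives the formula, and the last statement follows from Proposition \ref{prop:integral}.
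\end{proof}

\begin{proposition}\label{prop:boundary}
There is a klt pair $(X,\Theta)$ with $\Theta\sim_\Q-K_X$ such that $v_0$ is critical for $\Theta$, and $\Theta\geq\theta\,\partial X$ for some $\theta>0$.
\end{proposition}

\begin{proof}
Consider the subsystem of $|-NK_X|$ spanned by the effective divisors
$$\{g=0\}+2N(F_\infty-P),\qquad NT+F_0+(2N-1)F_\infty,\qquad NT+2NF_0,$$
where $g$ is pulled back from $\pr^2$. Let $\mfa$ be its base ideal, and put $c_0=1-\frac1N+\frac7\nu\in(0,1)$. We claim that
\begin{equation}\label{ideal}
A_X(v)-\tfrac1Nv(\mfa)\geq c_0\,v(F_t)
\end{equation}
for all $v$ and $t$, with equality exactly when $t=0$ and $v$ is proportional to $v_0$. There are four cases, according to the centre of $v$ on $X$.
\begin{enumerate}
\item The centre lies in $F_\infty$. The third divisor gives $v(\mfa)\leq Nv(T)$. As $(X,\partial X)$ is lc, the left side of \eqref{ideal} is at least $v(F_\infty)$, and the inequality is strict.
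\item The centre lies in neither $F_\infty$ nor $\{o\}\times\pr^1$. Then $v(\mfa)\leq v(g)$, and $\{g=0\}+F_t$ has simple normal crossings at the generic point of the centre. Since $1/N$ and $c_0$ are less than one, the inequality is strict.
\item The centre is $\{o\}\times\pr^1$, or a point of it outside $F_0\cup F_\infty$. Then $v(\mfa)=0$, and the inequality is again strict.
\item The centre is $(o,0)$. Near this point $\mfa=(g,t)$. Taking the product with $\pr^1$ of a log resolution of the pair in Lemma \ref{lem:curve} shows that $A_X(v)\geq\frac7\nu v(g)+v(F_0)$. Equality holds exactly for the valuations $\sum s_it^i\mapsto\min_i(xu(s_i)+yi)$ with $x,y>0$. Moreover,
$$\tfrac7\nu\,v(g)+\left(\tfrac1N-\tfrac7\nu\right)v(F_0)\geq\tfrac1N\min\left(v(g),v(F_0)\right),$$
with equality exactly when $v(g)=v(F_0)$. Adding these inequalities gives \eqref{ideal}, and both are equalities exactly when $v$ is proportional to $v_0$.
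\end{enumerate}

Choose an adapted resolution $\psi:X'\to X$ which principalises $\mfa$, such that $\sum G_i$ contains the preimages of $\partial X$ and of the zero locus of $\mfa$. Let $B_1,\dots,B_r$ be general members of our linear system, and let $B'_j$ be the free part of $\psi^*B_j$. Then $\sum G_i+\sum B'_j$ has simple normal crossings. Set
$$\Theta=\theta\,\partial X+\frac{1-\theta}{rN}\sum_jB_j,\qquad c=A_{X,\Theta}(v_0).$$
The crepant pullback of $\Theta$ is $\Theta'=\sum a_iG_i+\frac{1-\theta}{rN}\sum B'_j$. The numbers $a_i$ and $c$ are affine in $\theta$ and independent of $r$.

At $\theta=0$, the claim gives $0<c=c_0<1$ and $a_i+cm_i<1$ for $G_i\neq E$. Fix a small rational $\theta>0$ for which the inequalities $0<c<1$ and $a_i+cm_i<1$ persist. Then $(X,\Theta)$ is klt, and the condition for $v_0$ to be critical holds for all $t\in\Sigma$.

Finally, choose $r$ and a rational $x$ with $c<x<1-1/r$. For $t\notin\Sigma$,
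$$\Theta'+cF'_t=x\Big(\sum a_iG_i+\frac cxF'_t\Big)+(1-x)\Big(\sum a_iG_i+\frac{1-\theta}{rN(1-x)}\sum B'_j\Big).$$
Each bracket has simple normal crossings support and coefficients less than one. Thus $(X,\Theta+cF_t)$ is klt, and $v_0$ is critical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-threefold}]
Take $\Theta$ from Proposition \ref{prop:boundary}, and $\epsilon,\scU$ from Proposition \ref{prop:lc}. By Lemma \ref{lem:half}, we can fix an integer $k>2$ such that $L_1=5H-2P+kF$ satisfies
$$\frac c{S(L_1;v_0)}L_1\in\scU.$$
Let $G$ be a torus-invariant member of $|L_1|$. For a small rational $\tau>0$, put
$$\Delta=\Theta-\tau G,\qquad L=-K_X-\Delta\sim_\Q\tau L_1,\qquad\lambda=\frac{A_{X,\Delta}(v_0)}{S(L;v_0)}.$$
As $G$ is supported on $\partial X$, we have $0\leq\Delta\leq\Theta$, so $(X,\Delta)$ is log Fano. As $\tau\to0$ we have $A_{X,\Delta}(v_0)\to c$ and $\lambda\to\infty$. We may therefore fix $\tau$ such that
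\begin{equation}\label{open}
A_{X,\Delta}(v_0)<c+\epsilon,\qquad\lambda L\in\scU,\qquad\lambda>1.
\end{equation}
By Corollary \ref{cor:exact}, $\delta(X,\Delta)=\lambda$, and only multiples of $v_0$ compute it. The class $L$ satisfies \eqref{range}, so $1/\lambda\in\Q-\Q_{>0}\vartheta$ by Lemma \ref{lem:S}.
\end{proof}

\subsection{Removing the boundary}

We keep the pair just constructed. Write $\Delta=\beta B$, with $B$ an effective Cartier divisor and $\beta\in(0,1)$ rational. We will build a Fano fibration $W\to X$ which degenerates over $B$, beginning with its general fibre.

Let $p$ be a large even integer such that $s=\beta p$ is an integer, and put
$$q=p(p^2-1),\qquad\eta=6/q.$$
Consider the polynomial in $p$ variables
$$\Phi=x_1^p+\dots+x_s^p+\varphi(y_1,\dots,y_{p-s}),$$
where $\varphi$ is a sum of powers of the $y_i$. Three of these have exponent $p-1$, three have exponent $p+1$, and the rest, including $y_1$, have exponent $p$. Give a variable of exponent $n_i$ the weight $q/n_i$. Then $\Phi$ has degree $q$, and the weights sum to $q+6$.

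Let $\mathbb G=\C^*\times\mu_p$, where $\C^*$ acts with these weights and $\mu_p$ scales the $x_i$ simultaneously. Define
$$\widetilde V=\{\Phi=0\}\setminus\{0\},\qquad V=\widetilde V/\mathbb G.$$
The weights of the $y_i$ have no common factor, so each non-trivial element of $\mathbb G$ moves at least three coordinates. Hence $\mathbb G$ acts freely in codimension one on the smooth variety $\widetilde V$. By adjunction, $V$ is a klt Fano variety.

Let $\Omega$ be the residue of $dx\,dy/\Phi$. For $m$ divisible by $q$, a basis of $H^0(V,-mK_V)$ is given by the sections $M\Omega^{-m}$ with $M\in\scM_m$. Here $\scM_m$ is the set of monomials of weighted degree $6m$, in which $y_1$ has exponent less than $p$, and whose total degree in the $x_i$ is $p\,j(M)$ for an integer $j(M)$. We have $0\leq j(M)\leq\eta m$, and the upper bound is attained by a power of $x_1$.

The following estimate is in the style of Johnson--Koll\'ar \cite{JK}.

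\begin{lemma}\label{lem:alpha}
For each $D\in|-mK_V|$, the pair $(V,\frac p{24m}D)$ is lc.
\end{lemma}

\begin{proof}
Let $D$ be defined by a polynomial $\chi$ of weighted degree $6m$. It is enough to show that $\chi|_{\widetilde V}$ vanishes to order at most $24m/p$ at each point. By upper semicontinuity along $\C^*$-orbits, this order is at most the multiplicity $e$ of the scheme $\{\Phi=\chi=0\}$ at the origin.

Cut this scheme by $p-2$ general linear combinations of the monomials of $\Phi$. The result is supported at the origin, and by the weighted B\'ezout theorem has length $\frac{6m}q\prod n_i\leq\frac{6m}qp^p$. Each of the $p-2$ equations vanishes to order $p-1$ at the origin. Therefore
$$e\leq\frac{6m}q\cdot\frac{p^p}{(p-1)^{p-2}}\leq\frac{18mp^2}q\leq\frac{24m}p.$$
\end{proof}

Over an open set $X^\circ\subset X$ on which $B=\{\zeta=0\}$, define
$$W=\left\{\zeta\,(x_1^p+\dots+x_s^p)+\varphi(y)=0\right\}\big/\,\mathbb G,$$
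where the hypersurface is taken in $X^\circ\times(\C^p\setminus\{0\})$. Multiplying $\zeta$ by a unit is compensated by scaling the $x_i$ by a $p$-th root, which is well defined modulo $\mu_p$. So these pieces glue to a variety $W$, projective over $X$. The hypersurface is singular only where $y=0$, so is normal, and $\mathbb G$ acts freely on it in codimension one. Thus $W$ is normal, and $-K_W$ is $\Q$-Cartier and relatively ample.

Replacing $x_i$ by $\zeta^{1/p}x_i$ identifies $W$ with $X\times V$ over $X\setminus B$. Under this identification, the relative residue form of the hypersurface becomes $\zeta^{-\beta}\Omega$, and the monomial $M$ becomes $\zeta^{-j(M)}M$. As the equation is monic in $y_1$, the direct image of $\scO_W(-mK_{W/X})$ is locally freely generated by the sections $\zeta^{m\beta-j(M)}M\Omega^{-m}$. Hence
\begin{equation}\label{sections}
H^0(W,-mK_W)=\bigoplus_{M\in\scM_m}H^0(X,mL+j(M)B).
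\end{equation}
An element of the $M$-th summand with divisor $D_M$ corresponds on $X\times V$ to $\sigma_M\otimes M\Omega^{-m}$, where $\sigma_M\in H^0(X,-mK_X)$ has divisor
\begin{equation}\label{shift}
D_M+(m\beta-j(M))B.
\end{equation}

Take $p$ so large that $\eta<\beta$ and $L+xB$ satisfies \eqref{range} for $0\leq x\leq\eta$. This makes sense because $\beta B\sim_\Q-K_X-L$ lies in the span of $H,P,F$. The direct image of $\scO_W(-mK_W)$ is then a sum of ample line bundles, so $-K_W$ is ample.

\subsection{The threshold of the total space}

We compare valuations on $W$ with those on $X$, by an argument of the kind used in Zhuang's product theorem \cite{Zhuang}. Abbreviate $S_W(w)=S(-K_W;w)$, and put $\Delta_\eta=(\beta-\eta)B\leq\Delta$.

A section $\sigma$ of $-mK_W$ has a divisor on $W$ and a divisor on $X\times V$. For a valuation $w$, denote its values on these by $w_W(\sigma)$ and $w(\sigma)$ respectively. Then
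\begin{equation}\label{models}
\tfrac1m\left(w(\sigma)-w_W(\sigma)\right)=A_{X\times V}(w)-A_W(w)=:\ell(w).
\end{equation}

A valuation $v=x\ord_G$ on $X$ has the extension $\hat v=x\ord_{G\times V}$, which satisfies $\hat v(\sigma)=\min_Mv(\sigma_M)$. The system $|-mK_W|$ and the systems $|mL+j(M)B|$ are free. Minimising over $\sigma$ in \eqref{models} and using \eqref{shift}, we find $\ell(\hat v)=(\beta-\eta)v(B)$. Thus, for $\sigma$ in the $M$-th summand of \eqref{sections},
\begin{equation}\label{gauss}
A_W(\hat v)=A_{X,\Delta_\eta}(v),\qquad\hat v_W(\sigma)=v\left(D_M+(\eta m-j(M))B\right).
\end{equation}

Now let $w$ be any valuation on $W$. Its restriction $v$ to $\C(X)$ is divisorial or trivial \cite{BHJ}. In the trivial case, we take $\hat v$ to be trivial and set all invariants of $v$ and $\hat v$ to zero. Put $\Arel(w)=A_{X\times V}(w)-A_X(v)$.

\begin{lemma}\label{lem:reduce}
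We have $\Arel(w)\geq0$, with equality only if $w=\hat v$. For $p>24$ the variety $W$ is klt, and for all $\lambda'\geq1$,
$$A_W(w)-\lambda'S_W(w)\geq A_W(\hat v)-\lambda'S_W(\hat v)+\left(1-\frac{24\lambda'}p\right)\Arel(w).$$
\end{lemma}

\begin{proof}
Suppose $v=x\ord_G$, with $G$ a smooth divisor on a smooth model $X''$ of $X$. The centre of $w$ on $X''\times V$ dominates $G$, and $\Arel(w)$ is the log discrepancy of $w$ for the plt pair $(X''\times V,G\times V)$. This gives the first statement.

Pull back the divisor of $\sigma$ from $X\times V$ to $X''\times V$, and remove its component along $G\times V$. The remaining divisor restricts to a member of $|-mK_V|$ over each general point of $G$. By Lemma \ref{lem:alpha} and inversion of adjunction,
\begin{equation}\label{sandwich}
\hat v(\sigma)\leq w(\sigma)\leq\hat v(\sigma)+\frac{24m}p\Arel(w).
\end{equation}
If $v$ is trivial, then $\Arel(w)>0$ as $X\times V$ is klt, and \eqref{sandwich} follows from Lemma \ref{lem:alpha} on the general fibre over $X$.

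Choosing $\sigma$ with $w_W(\sigma)=0$, the first inequality in \eqref{sandwich} gives $\ell(w)\geq\ell(\hat v)$. Hence for every $\sigma\neq0$,
\begin{align*}
A_W(w)-\frac{\lambda'}mw_W(\sigma)&=A_X(v)+\Arel(w)+(\lambda'-1)\ell(w)-\frac{\lambda'}mw(\sigma)\\
&\geq A_W(\hat v)-\frac{\lambda'}m\hat v_W(\sigma)+\left(1-\frac{24\lambda'}p\right)\Arel(w).
\end{align*}
Take $\lambda'=1$ and $\hat v_W(\sigma)=0$. As $(X,\Delta_\eta)$ is klt, \eqref{gauss} gives $A_W(w)>0$, so $W$ is klt. For the last statement, average over a basis compatible with $w$. The average of $\frac1m\hat v_W(\sigma)$ is at most $S_m(-K_W;\hat v)$, and we let $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:SW}
We have $S_W(\hat v_0)\in\Q-\Q_{>0}\vartheta$, and $S_W(\hat v_0)\to S(L;v_0)$ as $p\to\infty$.
\end{lemma}

\begin{proof}
Count the monomials in the $x_i$ and in the $y_i$ separately. This shows that, as $m\to\infty$, the distribution of $j(M)/m$ on $\scM_m$ converges to the probability measure on $[0,\eta]$ with density proportional to $\varrho(x)=x^{s-1}(\eta-x)^{p-s-2}$. By \eqref{sections} and \eqref{gauss},
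$$S_W(\hat v_0)=\frac{\int_0^\eta(L+xB)^3\left(S(L+xB;v_0)+(\eta-x)v_0(B)\right)\varrho(x)\,dx}{\int_0^\eta(L+xB)^3\varrho(x)\,dx}.$$
This is a weighted average over $[0,\eta]$, so it converges to $S(L;v_0)$ as $\eta\to0$.

Let $d(x)>0$ be the coefficient of $H$ in $L+xB$. By Lemma \ref{lem:S} and Proposition \ref{prop:integral}, the function
$$(L+xB)^3\,S(L+xB;v_0)+\frac{3\,d(x)^4}{4\nu}\,\vartheta$$
is piecewise polynomial in $x$, with rational coefficients and break points. Its integral against $\varrho$ is rational, which proves the first statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-fano}]
For large $p$ we have shown that $W$ is a klt Fano variety. Put
$$\lambda'=\frac{A_W(\hat v_0)}{S_W(\hat v_0)}=\frac{A_{X,\Delta_\eta}(v_0)}{S_W(\hat v_0)}.$$
By Lemma \ref{lem:SW}, this number is transcendental and tends to $\lambda$ as $p\to\infty$. By \eqref{open}, we can fix $p$ such that $\Delta_\eta$ satisfies \eqref{near} and
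$$\lambda'(L+\eta B)\in\scU,\qquad1<\lambda'<p/24.$$

Let $v$ be a valuation on $X$. In each summand of \eqref{sections}, choose a basis compatible with both $v$ and $v_0$. Together these form a basis compatible with both $\hat v$ and $\hat v_0$. Let $D_m$ be the average, over this basis, of the effective divisors
$$\tfrac1m\left(D_M+(\eta m-j(M))B\right)\sim_\Q L+\eta B.$$
By \eqref{gauss}, $v(D_m)=S_m(-K_W;\hat v)$ and $v_0(D_m)=S_m(-K_W;\hat v_0)$. For large $m$, Proposition \ref{prop:lc} therefore applies to the boundary $\Delta_\eta$ and the divisor $\frac{A_{X,\Delta_\eta}(v_0)}{v_0(D_m)}D_m$. In the limit,
$$A_W(\hat v)-\lambda'S_W(\hat v)\geq\kappa(v).$$
By Lemma \ref{lem:reduce}, every valuation $w$ on $W$ satisfies $A_W(w)\geq\lambda'S_W(w)$, with equality only for multiples of $\hat v_0$. Hence $\delta(W)=\lambda'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-fg}]
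Uniqueness was established in the proofs of Theorems \ref{intro-fano} and \ref{intro-threefold}. Suppose the algebra were finitely generated. Then the sum of $\ord_E$ over a compatible basis of $H^0(mrL)$ would be, for large $m$, a quasi-polynomial in $m$ with rational coefficients. So $S(L;\ord_E)$ would be rational, and with it the stability threshold.
\end{proof}

\end{document}
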